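# First-order transition of the square-lattice cross-polytope model for every $n\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cross-polytope model, whose spins point to the $2n$ vertices $\pm\mathbf e_1,\dots,\pm\mathbf e_n$, is studied on the square lattice. Numerical work has indicated a first-order transition for the octahedron model ($n=3$), the 16-cell model ($n=4$) and a few larger $n$. We prove that, for every $n\ge3$, the latent heat is strictly positive and the spontaneous magnetization jumps at the ordering temperature. This range of $n$ is optimal. The proof uses neither integrability nor a large parameter. It maps the model to a height function with values in the $n$-regular tree, and shows that the fluctuations of this function are bounded uniformly in the temperature.

## I. Introduction

Planar ferromagnets of unit vectors with a continuous symmetry have no spontaneous magnetization at positive temperature [1]. Order returns when the vectors are restricted to the vertices of a regular polytope, and the nature of the transition then depends on the polytope.

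Three families of regular polytopes exist in every internal dimension $n$, and two of them are well understood. Hypercubes give independent Ising models. Simplices give Potts models, whose transition is discontinuous for more than four states. The proofs of this fact use the Bethe ansatz [2] or a coupling to the six-vertex model at the self-dual point [3].

The third family consists of the cross-polytope models, also called face-cubic models [4]. For $n=1,2$ they reduce to Ising models. For $n\ge3$ no exact solution is known, and neither is the exact transition temperature. A renormalization-group analysis predicts a first-order transition for $n>2$ [5]. Krcmar, Gendiar, Rapcan and Nishino [6] supported this with corner transfer matrix calculations. They estimated the latent heats $L_3=0.0516$ and $L_4=0.3172$, and found larger jumps for $n=5,6,10$. The rigorous methods available so far require a large number of states [7,8] or a large spatial dimension [9]. To our knowledge, no proof exists for the octahedron or the 16-cell on the square lattice.

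In this article we prove that the transition is of first order for all $n\ge3$. We represent the model by a height function on a tree, and study the fraction $p$ of a long segment whose heights lie beyond a given edge of the tree. Reflection positivity shows that $p$ can change only by small steps when the length of the segment is doubled. Percolation arguments show that $p$ rarely lies between $1/n$ and $1/2$. Together these facts localize the height function, either around a vertex or around an edge. The two cases are the disordered and the ordered phase, and one cannot turn continuously into the other.

Several ingredients come from earlier work. The graphical representation is a case of that of Lis [10], who relates it to the Domany–Riedel models. Tree-valued heights are familiar for loop models [11]. Lemmas 3 and 4 adapt arguments for integer-valued heights [12,13]. Lemma 8 is the crossing argument of Köhler-Schindler and Tassion [14], adapted to approximate symmetry. Reflection positivity has been used for sliding-scale infrared bounds [15], for harmonicity of height functions [16], and, with diagonal mirrors, for rotational invariance [17]. The dyadic recursion in Lemma 6 is modelled on one for stationary sequences [18]. The main new steps are Propositions 7, 9 and 10.

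Section II defines the model, states the theorem and introduces the height function. Section III contains the estimates and the proof of the theorem. Section IV gives our conclusions.

## II. Cross-polytope models

### A. Definitions and main statement

We place the sites $v$ on $(\mathbb Z+\frac12)^2$, so that the faces are indexed by $\mathbb Z^2$. Each site carries a spin $S_v\in\{\pm\mathbf e_1,\dots,\pm\mathbf e_n\}$, and

$$H=-\sum_{\langle v,v'\rangle}S_v\cdot S_{v'},\qquad \beta=1/T>0 .$$

Let $\langle\cdot\rangle^{\rm f}$ and $\langle\cdot\rangle^+$ be the infinite-volume states with free boundary conditions and with boundary spins $\mathbf e_1$. The bond energy is $U=-\langle S_v\cdot S_{v'}\rangle$ and the spontaneous magnetization is $M=\langle S_v^1\rangle^+$. The ordering temperature is defined by $\beta_n=1/T_n=\inf\{\beta:M(\beta)>0\}$. The high-temperature expansion and the Peierls argument give $0<\beta_n<\infty$.

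**Theorem.** *For every $n\ge3$,*

$$L_n=\lim_{T\downarrow T_n}U-\lim_{T\uparrow T_n}U=\langle S_v\cdot S_{v'}\rangle^+_{\beta_n}-\langle S_v\cdot S_{v'}\rangle^{\rm f}_{\beta_n}>0,\qquad M(\beta_n)>0 .$$

Label the spin states by angles $\theta\in\frac\pi n\mathbb Z$ modulo $2\pi$, with $\mathbf e_1$ at $0$ and opposite spins differing by $\pi$. Then

$$S\cdot S'=\frac1n\sum_{0<k<2n,\ k\text{ odd}}\cos k(\theta-\theta').$$

Ginibre's inequalities [19] therefore apply. For every integer combination $A$ of angles, $\langle\cos A\rangle$ is nonnegative and increasing in each coupling, while $\langle\sin A\rangle=0$. We use the following standard consequences.

- Both states exist along any exhaustion of the lattice and are invariant under its symmetries. The plus state is mixing.
- We have $\langle\cos A\rangle^{\rm f}\le\langle\cos A\rangle^+$. Both sides increase with $\beta$. The former is left-continuous and the latter right-continuous.
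- The two bond energies are the one-sided limits of $U$. We call $\beta$ *regular* if they agree. All but countably many $\beta$ are regular.

### B. Axes and odd bonds

Write $S_v=\pm\mathbf e_{\sigma_v}$ and call $\sigma_v$ the *axis* of $v$. Split each factor $e^{\beta S_v\cdot S_{v'}}$ into its $\cosh$ and $\sinh$ parts, and let $\eta$ be the set of bonds where $\sinh$ is chosen. Summing over the signs forces $\eta$ to have even degree at each site. The bond weights are

$$\sinh\beta\;\delta_{\sigma_v\sigma_{v'}}\ \text{ on }\eta,\qquad 1+(\cosh\beta-1)\,\delta_{\sigma_v\sigma_{v'}}\ \text{ off }\eta. \tag{1}$$

The probability of a local pattern of $(\sigma,\eta)$ is the mean of a local spin observable. This observable is a product of axis indicators and of one factor $e^{-\beta S\cdot S'}\sinh(\beta S\cdot S')$ or $e^{-\beta S\cdot S'}\cosh(\beta S\cdot S')$ per bond. The free state thus defines a law $\mu$ of $(\sigma,\eta)$, invariant under lattice symmetries and under permutations of the axes.

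**Lemma 1.** *(a) At a regular $\beta$, the two states agree on observables invariant under a global rotation of the angles by $\pi/n$. Moreover, local $\mu$-probabilities are continuous at $\beta$, and $\mu$ is mixing on events invariant under permutations of the axes.*

*(b) If $M(\beta)=0$, then $\beta$ is regular and $\mu$ is mixing.*

*Proof.* (a) We follow Ref. [20]. Let $\theta,\theta'$ be independent samples of the plus and free states, with primes marking functions of $\theta'$. For integer combinations $A,B$ and real $\lambda$,

$$\mathbb E\big[(\cos A-\cos A')\,e^{\lambda\cos B\cos B'}\big]\ge0 .$$

To see this in finite volume, put $\theta=\alpha-\gamma$ and $\theta'=\alpha+\gamma$. At each site, $\alpha$ and $\gamma$ both range over $\frac\pi n\mathbb Z$ or both over $\frac\pi n(\mathbb Z+\frac12)$. The functions $\cos A\pm\cos A'$ and $e^{\lambda\cos B\cos B'}$ have the form $f(\alpha)f(\gamma)$ with $f$ real. Expanding the Boltzmann factors therefore gives a sum of squares.

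Suppose that $\langle\cos A\rangle$ and $\langle\cos B\rangle>0$ are the same in both states. The left side then vanishes at $\lambda=0$, and hence so does its derivative. Thus $\cos A\cos B$ has the same mean in both states. By monotonicity, so does each of $\cos(A\pm B)$.

At a regular $\beta$ we may take $B=\theta_v-\theta_{v'}$ for neighbouring sites. Induction then covers every $A$ whose coefficients sum to zero, which is the first claim. The other two follow from the one-sided continuities and from the mixing of the plus state.

(b) Expand the Boltzmann factors in power series. Given the axes, this produces a sourceless Ising current on the bonds with equal axes, whose odd bonds form $\eta$. With plus boundary conditions, merge the boundary into one vertex $\partial$.

By the switching lemma [21], the conditional probability that the current joins $v$ to $\partial$ is at most the conditional mean of $S_v^1$. The unconditional probability therefore tends to $0$ when $M=0$. Given the cluster of $\partial$, the rest of the system has the free law. Hence the two states give the same law to $(\sigma,\eta)$. They also give the same mean current per bond, which is $\beta\langle S_v\cdot S_{v'}\rangle$. ∎

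### C. Heights on a tree

Let $\mathbb T$ be the $n$-regular tree, with edges labelled by axes so that each axis appears once at each vertex. To each face $u$ we assign a vertex $\phi(u)$ of $\mathbb T$. The value of $\phi$ changes only across bonds of $\eta$, where it moves along the edge labelled by the axis of that bond. This is consistent, because an even number of bonds of $\eta$ meet at each site and they share one axis. To a site $v$ we assign the edge $\phi(v)$ with label $\sigma_v$ at $\phi(u)$, where $u$ is any face adjacent to $v$.

Conversely, any $\phi$ for which $\phi(v)$ is incident to $\phi(u)$ for all adjacent pairs determines $(\sigma,\eta)$. In a finite box the exterior counts as a single face. By (1), a bond $vv'$ between faces $u,u'$ has weight

$$\begin{cases}\sinh\beta&\text{if }\phi(u)\ne\phi(u'),\\ \cosh\beta&\text{if }\phi(u)=\phi(u')\text{ and }\phi(v)=\phi(v'),\\ 1&\text{if }\phi(v)\neq\phi(v').\end{cases}\tag{2}$$

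Let $\nu$ be the $\sigma$-finite measure obtained by sampling $(\sigma,\eta)$ from $\mu$ and summing over all values of $\phi(0)$. It is the local limit of finite-volume measures with weights (2). It is invariant under lattice symmetries and under automorphisms of $\mathbb T$. We also attach independent uniform variables $\zeta_{vv'}\in[0,1]$ to the bonds. We write $\nu[F]$ for integrals and $\|\cdot\|$ for the norm of $L^2(\nu)$.

Fix an edge $e_0$ of $\mathbb T$. Let $h$ be the signed distance of $\phi$ from the midpoint of $e_0$, counted in half-edges. It is odd on faces and even on sites. For a face $u$, set

$$\chi_u=\mathbf 1[h(u)>0].$$

Integrating a function of $\chi$ against $\nu$ amounts to summing it over all oriented edges in place of $e_0$, averaging under $\mu$, and dividing by $n$. In particular, $\|\chi_u-\chi_{u'}\|^2=\frac2n\,\mu[\operatorname{dist}(\phi(u),\phi(u'))]$.

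A *mirror* is a line $x_1=c$ or $x_2=c$ with $c\in\frac12\mathbb Z$, or a line $x_1\pm x_2=c$ with $c\in\mathbb Z$.

**Lemma 2.** *Let $\vartheta$ be the reflection in a mirror. If $F\in L^2(\nu)$ is local and depends only on one side of the mirror and on the heights on it, then $\nu[F\,\vartheta F]\ge0$. Consequently, for local $G\in L^2(\nu)$ on the other side,*

$$\nu[FG]^2\le\nu[F\,\vartheta F]\,\|G\|^2. \tag{3}$$

*Proof.* Take a symmetric box, and fix the heights on the mirror and on the exterior face. A diagonal mirror then decouples the two sides. For a horizontal or vertical mirror, the two sides are coupled by a product of kernels. Up to constants, each kernel is $\delta$, or $1+(\cosh\beta-1)\delta$, or the matrix $\begin{pmatrix}\cosh\beta&\sinh\beta\\ \sinh\beta&\cosh\beta\end{pmatrix}$. All of these are positive semidefinite. Pass to the limit, and use the Cauchy–Schwarz inequality to get (3). ∎

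Next, tile the plane by squares of side $\frac12$ centred at the sites, faces and bond midpoints. Site tiles are black and face tiles are white. The tile of a bond $vv'$ is black if $h(v),h(v')\ge0$, except when $h(u)=h(u')=-1$ and $\zeta_{vv'}\le1/\cosh\beta$. All other bond tiles are white.

Black and white paths are polygonal curves inside the respective regions. The usual planar duality holds in rectangles with integer corners. We write $\Lambda_r=[-r,r]^2$.

**Lemma 3.** *Let $P$ be $\nu$ conditioned on the values of $h$ on a finite nonempty set of faces. Under $P$, the colouring is positively associated.*

*Proof.* Blackness is increasing in $(h,\zeta)$. It therefore suffices to check the FKG lattice condition [22] for $h$ in a finite box.

Given $h$, the function $\phi$ is specified by labels in $\{1,\dots,n-1\}$. For each odd $k>0$, every site with $h>k$ has a label that records the branch taken at level $k$. Negative levels are symmetric. By (2), the weight of $h$ is

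$$\prod_{vv'}\cosh\beta\,(\tanh\beta)^{|h(u)-h(u')|/2}(\cosh\beta)^{-|h(v)-h(v')|/2}\ \prod_{k\text{ odd}}Z_k(h).$$

Here $Z_k$ is the partition function of the level-$k$ labels, with a factor $e^{-K_{vv'}}$ for each pair of unequal neighbours. For $k>0$, the coupling is $K=\infty$ if $\max(h(u),h(u'))>k$. Otherwise it is $K=\ln\cosh\beta$ if $\min(h(v),h(v'))>k$, and $K=0$ if not.

The first product is log-supermodular. Extending the labels to all sites changes $Z_k$ only by a product of one-site factors. The resulting Potts partition function is decreasing in the couplings, and it is log-supermodular in them by Ginibre's inequality.

For two height functions we have $K(h\wedge h')\le K(h)\wedge K(h')$. We also have $K(h\vee h')=K(h)\vee K(h')$, except on bonds whose two sites have heights $(k+1,k-1)$ in one function and $(k-1,k+1)$ in the other. Such a bond costs at most a factor $\cosh\beta$, at a single level. It gains a factor $\cosh^2\beta$ in the first product. The lattice condition follows. ∎

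**Lemma 4.** *Let $P$ be as in Lemma 3, with the conditioned faces outside $\Lambda_{r+2}$. Let $\mathcal W$ and $\mathcal B$ be the events that $\Lambda_r$ contains a white, respectively black, circuit surrounding $\Lambda_{R+1}$. There is an event $\mathcal B'\supset\mathcal B$ such that, for every face $u\in\Lambda_R$,*

$$P[\chi_u\mathbf 1_{\mathcal W}]\le\tfrac1n P(\mathcal W),\qquad P[\chi_u\mathbf 1_{\mathcal B'}]\ge\tfrac12P(\mathcal B').$$

*Proof.* Let $o$ be the endpoint of $e_0$ with $h=-1$. A bond with both faces at $o$ has weight $1+(\cosh\beta-1)\delta_{\phi(v)\phi(v')}$. Call it *cut* when the first term is chosen, that is, when $\phi(v)\ne\phi(v')$ or $\zeta\le1/\cosh\beta$.

Each cluster of uncut bonds lies in one of the $n$ branches at $o$. We may move it to another branch by an automorphism fixing $o$, together with its adjacent faces that are not at $o$. This does not change the weight. The black bonds are exactly the uncut bonds in the branch of $e_0$.

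On $\mathcal W\cap\{\chi_u=1\}$, the cluster of the corners of $u$ is black, so it lies inside the white circuit. Moving it to any of the other $n-1$ branches preserves both $\mathcal W$ and the conditioning. These $n-1$ maps are injective, with disjoint images in $\{\chi_u=0\}$. This proves the first bound.

For the second bound, a bond with both sites at $e_0$ has weight $\sinh\beta+e^{-\beta}\delta_{\phi(u)\phi(u')}$. Join its two faces when the second term is chosen, that is, when $\phi(u)=\phi(u')$ and $\zeta\le e^{-\beta}/\cosh\beta$. Join the faces across all other bonds as well. Each cluster of joined faces lies on one side of $e_0$, and it can be reflected to the other side without changing the weight.

Let $\mathcal B'$ be the event that some closed curve in $\Lambda_r$ surrounds $\Lambda_{R+1}$ and avoids all clusters with $h<0$. These clusters are white, since $e^{-\beta}\le1$, so $\mathcal B\subset\mathcal B'$. Reflecting the cluster of $u$ maps $\mathcal B'\cap\{\chi_u=0\}$ injectively into $\mathcal B'\cap\{\chi_u=1\}$ and preserves the conditioning. ∎

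## III. Rigorous results

In this section $C$ and $c$ denote positive constants that do not depend on $\beta$, on $n\ge3$, or on the scales. We write $F_z$ for the translate of an observable by $z$, and $F^t$ for its horizontal translate by $t$.

### A. Consequences of reflection positivity

**Lemma 5.** *All observables below are local.*

*(a) If $\psi$ depends on the faces of one column and $\psi^1-\psi\in L^2$, then $\|\psi^t-\psi\|^2$ is concave and nondecreasing in $t\in\mathbb N$.*

*(b) Let $F=\psi_z-\psi\in L^2$. Suppose that $2m-1$ mirrors perpendicular to $z$, spaced by $z/2$, each separate $F$ from $G$. Then $|\nu[FG]|\le m^{-1}\|\psi_{mz}-\psi\|\,\|G\|$.*

*(c) Let $F\in L^2$ be supported in $\Lambda_r$, and let $\gamma$ be a lattice symmetry with $\gamma0\in\Lambda_r$. If $G$ is supported in the cone $\{x_2\le-t-|x_1|\}$, or in one of its quarter turns, then*

$$|\nu[(F-\gamma F)G]|\le C(r/t)^{1/2}\|F\|\,\|G\|.$$

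*Proof.* (a) Put the column at $x_1=0$, and let $D(t)=\|\psi^t-\psi\|^2$ and $F=\psi-\psi^1$. The mirror $x_1=(t+1)/2$ gives

$$0\le2\nu[F\,\vartheta F]=2D(t)-D(t-1)-D(t+1).$$

A nonnegative concave sequence is nondecreasing.

(b) Number the reflections $\vartheta_0,\dots,\vartheta_{2m-2}$ in the direction of $z$, and let $f(k)=\nu[F\,\vartheta_kF]$. With $\Sigma=\sum_{l<m}F_{lz}=\psi_{mz}-\psi$,

$$\sum_{l,l'<m}f(2m-2-l-l')=\nu[\Sigma\,\vartheta_{2m-2}\Sigma]\le\|\Sigma\|^2 .$$

Hence $f(k)\le m^{-2}\|\Sigma\|^2$ for some $k$, and (3) applies.

(c) We may assume $t\ge Cr$. The symmetry $\gamma$ is a product of a bounded number of reflections in horizontal or diagonal mirrors within distance $Cr$ of the origin. By telescoping, it suffices to bound $\nu[OG]$ for an observable $O$ that is supported in $\Lambda_{Cr}$ and odd under one such reflection.

Let $z$ be the primitive normal of this mirror that points toward the cone. Let $\vartheta_k$ be the reflection in the mirror shifted by $kz/2$. Then $f(k)=\nu[O\,\vartheta_kO]=-\nu[OO_{kz}]$ is nonnegative for $k\ge k_0=Cr$. Letting $N\to\infty$ in

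$$0\le N^{-1}\Big\|\sum_{k<N}O_{kz}\Big\|^2=\|O\|^2-2\sum_{0<k<N}(1-k/N)f(k)$$

gives $\sum_{k\ge k_0}f(k)\le k_0\|O\|^2$. So $f(k)\le C(r/t)\|O\|^2$ for some $k\in[k_0,t/2]$. This mirror separates $O$ from $G$, and (3) applies. ∎

### B. Averages over segments

Let $p_j(x)$ be the average of $\chi$ over the $2^j$ faces $x+(0,y)$ with $0\le y<2^j$. Define

$$d_j(y)=p_j(0,y)-p_j(0,y+2^j),$$

$$a_j=\|p_j(2^j,0)-p_j(0,0)\|^2,\qquad b_j=\|d_j(0)\|^2,\qquad q_j=\nu[d_j(0)^4].$$

Clearly $a_0\le1$ and $q_j\le b_j$.

We also have $b_j\le9a_j$. Indeed, by Lemma 5(a), $p_j(0)$ is within $\sqrt{a_j}$ of the average of $\chi$ over the square $[0,2^j)^2$. That average changes by at most $\sqrt{a_j}$ under a horizontal shift by $2^j$. By symmetry the same holds for a vertical shift.

Since $p_{l+1}(0)-p_l(0)=-\frac12d_l(0)$, we obtain for $k\ge j$ and $z\in\{0,\pm1\}^2$

$$\|p_j(x+2^kz)-p_j(x)\|\le C(k-j+1)\max_{j\le l\le k}\sqrt{a_l}. \tag{4}$$

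**Lemma 6.** *Fix $j$, and put $s=2^j$ and $Z_k(y)=p_k(s,y)-p_k(0,y)$.*

*(a) For $i\ge j$, we have $a_i\le2^{i-j}\|Z_i(0)\|^2\le Ca_j$. In particular, $a_i\le C$.*

*(b) Let $W$ be local, with $|W|\le1$, and supported in $\{0,s\}\times(-\infty,0)$. For $g\geq 0$ and $j+g<i$,*

$$2^{i-j}\|WZ_i(0)\|^2\le C2^g\operatorname*{avg}_y\big\|W\big(d^{\,s}_{j+g}(y)-d_{j+g}(y)\big)\big\|^2+C2^{-g/2}a_j ,$$

*where $y$ runs over the multiples of $2^{j+g+1}$ in $[0,2^i)$.*

*(c) For all $N$, we have $\sum_{j<N}a_j\le C+C\sum_{j<N}b_j$.*

*Proof.* Let $G$ be supported in $\{0,s\}\times(-\infty,y)$, and let $\hat a_k=\max_{j\le l\le k}a_l$. The observable $Z_j(y+ls)$ is the sum of an increment of $p_j$ along $(s,-s)$ and an increment along the vertical. For each of them, at least $l-2$ mirrors as in Lemma 5(b) separate it from $G$. Apply that lemma with a power of two $m$ comparable to $l$, and use (4). For bounded $l$, use the Cauchy–Schwarz inequality instead. For $l<2^{k-j}$ this gives

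$$|\nu[Z_j(y+ls)G]|\le C\,\frac{k-j+1}{l+1}\sqrt{\hat a_k}\,\|G\| .$$

Averaging over $l$ yields

$$|\nu[Z_k(y)G]|\le C2^{j-k}(k-j+1)^2\sqrt{\hat a_k}\,\|G\|. \tag{5}$$

For $j\le k\le i$, let $A_k=2^{k-j}\operatorname{avg}_y\|WZ_k(y)\|^2$, where $y$ runs over the multiples of $2^k$ in $[0,2^i)$. For $k<i$, group these terms into consecutive pairs $Y=Z_k(y)$ and $Y'=Z_k(y+2^k)$. Put

$$\Gamma_k=2^{k-j}\operatorname{avg}\nu[W^2YY'],\qquad B_k=2^{k-j-1}\operatorname{avg}\|W(Y-Y')\|^2,$$

where the averages run over the pairs. Then $A_{k+1}=A_k+\Gamma_k$ and $A_k=B_k+\Gamma_k$. Applying (5) to $Y'$ with $G=W^2Y$ gives

$$|\Gamma_k|\le\rho_k\sqrt{A_k},\qquad \rho_k=C(k-j+1)^22^{-(k-j)/2}\sqrt{\hat a_k}.$$

Therefore

$$\sqrt{A_{k+1}}\le\sqrt{A_k}+\rho_k,\qquad \sqrt{A_k}\le\sqrt{B_k}+\rho_k. \tag{6}$$

First take $W=1$. Then $A_j=a_j$, and $a_k\le A_k$ by Lemma 5(a). By (6), $\max_{l\le k}\sqrt{A_l}$ grows by a factor of at most $1+C(k-j+1)^22^{-(k-j)/2}$ at each step. The product of these factors converges, which proves (a).

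It follows that $\sum_{k\ge j+g}\rho_k\le C2^{-g/4}\sqrt{a_j}$. For general $W$, (6) now gives (b).

Finally, (b) with $W=1$ gives $a_{j+g+1}\le C2^gb_{j+g}+C2^{-g/2}a_j$. Fix $g$ large and sum over $j$ to obtain (c). ∎

### C. The averages change by small steps

The next estimate says that fourth moments of increments are much smaller than second moments. It is suggested by the Jost–Schroer theorem [23], according to which a field with a free two-point function is free, and so cannot be bounded. We do not use that theorem.

**Proposition 7.** *With $\kappa=1/960$, we have $q_i\le Ci^{-\kappa}a_{\lfloor i/3\rfloor}$ for all $i\ge1$.*

*Proof.* We may assume that $i$ is large. Put $R=2^i$, $\bar a=a_{\lfloor i/2\rfloor}$ and $X_l=d_i(lR)$. Then $|X_l|\le1$ and $\|X_l\|^2\le C\bar a$.

*Step 1: products of disjoint increments vary slowly.* Let $\psi=X_0X_d$ with $d\ge2$. We claim that

$$\|\psi^t-\psi\|^2\le C\,(t/R)\,i^{-1/4}\,\bar a\qquad(t\ge R). \tag{7}$$

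Take $j\in[i/2,3i/4]$, $s=2^j$, and $g$ with $2^g\asymp i^{1/2}$. We have

$$\psi^s-\psi=X_0^s(X_d^s-X_d)+X_d(X_0^s-X_0).$$

This is a sum of four terms $\pm WZ_i(y)$. In each, $W$ is a copy of some $X$ in column $0$ or $s$, lying entirely below or entirely above $Z_i(y)$. Lemma 6(b), or its mirror image, applies to each term.

In the resulting bound, move $W$ to the same column as the factor $d_{j+g}$ that it multiplies. Since $|d_{j+g}|\le1$, this costs at most $C2^g\|X^s-X\|^2\le C2^{g+j-i}\bar a$, by Lemma 6(a). After a translation, both factors lie in column $0$. Each term is thus bounded by

$$2^{i-j}\|WZ_i\|^2\le C2^g\,\nu\Big[X^2\operatorname*{avg}_y d_{j+g}(y)^2\Big]+C\big(2^{g-i/4}+2^{-g/2}\big)\bar a ,$$

where $X$ is a fixed translate of $X_0$ that does not depend on $j$.

The $d_k(y)$ are Haar coefficients of a function with values in $[0,1]$. Bessel's inequality therefore gives $\sum_{k<i}\operatorname{avg}_yd_k(y)^2\le1$ for every configuration. Averaging over the roughly $i/4$ values of $j$, we find one for which $2^{i-j}\|\psi^s-\psi\|^2\le Ci^{-1/4}\bar a$. Lemma 5(a) then gives (7).

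*Step 2: these products are small.* For $l\ge1$, let $F=X_0X_d-X_lX_{l+d}$. We have $\|F\|^2=\nu[FF^t]+\frac12\|F^t-F\|^2$. Take $t=\lceil i^{1/8}\rceil R$. Bounding the first term by Lemma 5(c) and the second by (7) gives

$$\|X_0X_d-X_lX_{l+d}\|\le C(l+d)^{1/4}i^{-1/32}\sqrt{\bar a}. \tag{8}$$

For $l\ge d$, use (8) twice. First replace one factor $X_0X_d$ by $X_lX_{l+d}$, and then replace $X_dX_{l+d}$ by $X_{2l}X_{3l}$. This yields

$$\|X_0X_d\|^2\le\nu[X_0X_lX_{2l}X_{3l}]+Cl^{1/4}i^{-1/32}\bar a .$$

The factor $X_{3l}$ is odd under a reflection, so Lemma 5(c) bounds the first term by $Cl^{-1/2}\bar a$. Choosing $l=\max(d,\lceil i^{1/24}\rceil)$, we obtain

$$\|X_0X_d\|^2\le Cd^{1/4}i^{-1/48}\bar a\qquad(d\ge2). \tag{9}$$

*Step 3: fourth powers.* For $m=2^k$ we have $d_{i+k}(0)=\sum_lc_lX_l$. Here $c_l=\min(l+1,2m-1-l)/m$ for $0\le l\le2m-2$, and $c_l=0$ otherwise.

Expand the fourth power. Consider the monomials that contain two indices differing by at least $2$. By (9) and the Cauchy–Schwarz inequality, they contribute at most $Cm^5i^{-1/96}\bar a$ in total. The remaining monomials sum to $\sum_lQ(c_l,c_{l+1})$, where

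$$Q(x,y)=\nu[(xX_0+yX_1)^4]-\tfrac12(x^4+y^4)\,q_i .$$

By reflection symmetry, $Q$ is a symmetric polynomial. Its coefficients are $O(q_i)$. With $\lambda=Q(1,1)$, the difference $Q-\frac\lambda2(x^4+y^4)$ vanishes on the diagonal, so it is divisible by $(x-y)^2$. Since $\sum_l(c_l-c_{l+1})^2=2/m$, we get

$$\Big|q_{i+k}-\lambda\sum_lc_l^4\Big|\le C\big(m^{-1}+m^5i^{-1/96}\big)\bar a .$$

Here $\sum_lc_l^4\asymp m$ and $q_{i+k}\le C\bar a$. Taking $m\asymp i^{1/480}$ shows that $|\lambda|\le Ci^{-1/480}\bar a$. Taking next $m\asymp i^{1/960}$ gives $q_{i+k}\le Ci^{-1/960}\bar a$. Since $k=O(\ln i)$, the proposition follows from Lemma 6(a). ∎

### D. Circuits under approximate symmetry

The theorem of Ref. [14] assumes exact symmetry, which our conditioned measures lack. We therefore prove the version that we need.

**Lemma 8.** *There are $\varepsilon_0,c_0>0$ with the following property. For each $R=2^j$, $j\ge1$, there is a list of at most $Cj$ pairs $(E,\gamma)$, where $E$ is an event of the colouring in $\Lambda_{CR}$ and $\gamma$ is a lattice symmetry with $\gamma0\in\Lambda_{CR}$. Suppose that $P$ is positively associated and that $|P(E)-P(\gamma E)|\le\varepsilon_0$ for all listed pairs. Then, for one of the two colours, $\Lambda_{CR}$ contains a circuit of that colour surrounding $\Lambda_{R+1}$ with probability at least $c_0$.*

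*Proof.* The scales are the numbers $\ell=32\cdot4^k$, up to the first one that is at least $R$. At each scale we compare a bounded number of events with a bounded number of their images. These comparisons, for both colours and both orientations, form the list.

An *arm of size $r$* is a path in $[-\frac{33}{32}r,\frac{33}{32}r]\times[-r,r]$ that joins the middle intervals $|x_1|\le r/32$ of the top and bottom sides. We use the following gluing fact.

(G) *Suppose that the arm of one colour fails with probability at least $\delta$. Then the other colour crosses $[-20r,20r]\times[-r,r]$ lengthwise with probability at least $c(\delta)>0$, provided that $\varepsilon_0$ is small in terms of $\delta$.*

Indeed, by duality the other colour joins the two boundary arcs that lie between the middle intervals. One of five events then has probability at least $\delta/5$. The first is a lengthwise crossing of the rectangle, whose translates are glued by rotated copies. The other four are the symmetric images of the event that the left arc is joined to the part $x_1\ge r/32$ of the bottom side. This event and its mirror image together produce an arch over the middle interval, and translated arches contain a long crossing. Positive association gives (G). Four long crossings give a circuit.

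Call $\ell$ *typical* if the arms of both colours, of sizes $\ell$ and $3\ell$, all have probability at least $0.99$. Their listed images then have probability at least $0.98$. If the top scale is not typical, (G) finishes the proof.

Otherwise, let $\ell_0<\dots<\ell_K$ be the maximal run of consecutive typical scales ending at the top. Let $\mathsf R_k$ be the centred rectangle with half-sides $\frac54\ell_k$ and $\ell_k$. Its long side is horizontal for even $k$ and vertical for odd $k$.

One colour, say black, crosses $\mathsf R_0$ lengthwise with probability at least some $c_1>0$. This follows from (G) at the scale $\ell_0/4$. If $\ell_0=32$, it follows instead from positive association, since a given bond has one of the two colours with probability at least $\frac12$.

A *rung* is a curve in $\mathsf R_0$ that joins its long sides. Let $\mathcal Q_k$ be the event that each short side of $\mathsf R_k$ is joined, by a black path in $\mathsf R_k$, to a black rung. We show by induction that $P(\mathcal Q_k)\ge\frac12$ for $k\ge1$.

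Say that $\mathsf R_k$ is horizontal. Put $\ell=\ell_k$ and $J=[-\frac3{32}\ell,\frac3{32}\ell]\times\{-\ell\}$. Consider two increasing events:

- $\mathcal D$: a black path in $\mathsf R_k$ joins $J$ to a short side.
- $\mathcal E$: some black path in $\mathsf R_k$ joins $J$ to the top side and contains no rung.

The white arms of size $\ell$ centred at $(\pm\frac5{32}\ell,0)$ together exclude $\mathcal D$. Hence $P(\mathcal D)\le0.04$.

For $k=0$, the event $\mathcal E$ is empty. For $k\ge1$, we have $\mathcal E\cap\mathcal Q_k\subset\mathcal D$. Indeed, a path $\pi$ that contains no rung is avoided by some curve crossing $\mathsf R_0$ lengthwise. This curve meets both rungs of $\mathcal Q_k$, and so completes a lengthwise crossing of $\mathsf R_k$. The path $\pi$ must meet this crossing in one of its two black parts, which implies $\mathcal D$. Positive association now gives $P(\mathcal E)\le0.08$.

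The black arm of size $3\ell$ centred at $(0,2\ell)$ runs inside $\mathsf R_{k+1}$ from $J$ to the top side of $\mathsf R_{k+1}$. Outside $\mathcal D\cup\mathcal E$, it contains a rung. So the top side is joined to a rung with probability at least $0.86$. The same holds for the bottom side, and hence $P(\mathcal Q_{k+1})\ge0.72$.

Finally, a black lengthwise crossing of $\mathsf R_0$ meets every rung. Thus black crosses $\mathsf R_K$ lengthwise with probability at least $c_1/2$. Such a crossing excludes a white arm of size $\ell_K$, and (G) gives the circuit. ∎

### E. A forbidden window, and localization

Let $I=[0.39,0.43]$ and $I'=[0.37,0.45]$. Both intervals lie strictly between $1/n$ and $1/2$, because $n\ge3$. Put $w_j=\nu(p_j(0)\in I)$.

**Proposition 9.** *For $j\ge1$, we have $w_j\le Cj^{-2}+Cj^{-\kappa/2}a_{\lfloor j/3\rfloor}$.*

*Proof.* The recursion $p_{l+1}(0)=\frac12\big(p_l(0)+p_l(0,2^l)\big)$ and the fact that $p_0\in\{0,1\}$ give

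$$\nu[p_j(1-p_j)]=\tfrac14\sum_{l<j}b_l. \tag{10}$$

Hence $\nu(p_j\in I')\le Cj$, and we may assume that $j$ is large.

Put $R=2^j$ and $t=2^kR$, with $j^4\le2^k<2j^4$. Let $p=p_j(0,0)$ and $p'=p_j(0,-t)$. Split the event $\{p'\in I\}$ into atoms according to the values of $h$ on the segment that defines $p'$. Let $P$ denote $\nu$ conditioned on an atom, and let $V=\mathbf 1[p\in I']$.

Fix $\varepsilon<\min(\varepsilon_0/4,c_0/20)$. Call an atom *asymmetric* if $|P[F-\gamma F]|>\varepsilon$ for some pair $(E,\gamma)$ of Lemma 8 and some $F\in\{V,V\mathbf 1_E\}$.

For each such $F$ and $\gamma$, let $G$ equal $P[F-\gamma F]$ on each atom and $0$ elsewhere. Then $\|G\|^2=\nu[(F-\gamma F)G]$, so Lemma 5(c) gives

$$\|G\|^2\le C(R/t)\|F\|^2\le Cj^{-3}.$$

Summing over the list, we see that the asymmetric atoms have total mass at most $Cj^{-2}$.

We claim that every other atom has $P(p\notin I')>\varepsilon$. Suppose that one does not. Then $P[V]\ge1-\varepsilon$ and $P[\gamma V]\ge1-2\varepsilon$, so $|P(E)-P(\gamma E)|\le4\varepsilon$ for all listed pairs. By Lemmas 3 and 8, one of the events $\mathcal W,\mathcal B'$ of Lemma 4 has probability at least $c_0$.

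Given $\mathcal W$, the mean of $p$ is at most $\frac13$. Given $\mathcal B'$, it is at least $\frac12$. In both cases, Markov's inequality shows that $p\notin I'$ with conditional probability at least $0.09$. Hence $P(p\notin I')\ge0.09\,c_0>\varepsilon$, a contradiction.

It follows that

$$w_j\le Cj^{-2}+\varepsilon^{-1}\nu(|p-p'|\ge0.02)\le Cj^{-2}+C\nu[(p-p')^4].$$

The triangle inequality in $L^4$ gives $\nu[(p-p')^4]^{1/4}\le\sum_{l=j}^{j+k}q_l^{1/4}$. Since $k=O(\ln j)$, Proposition 7 completes the proof. ∎

Call a $C^2$ function $\Xi$ on $[0,1]$ *admissible* if $\Xi(p)=\Xi(1-p)$, $\Xi(0)=0$, and $\Xi''$ is supported in $[0.40,0.42]\cup[0.58,0.60]$.

**Proposition 10.** *We have $\sup_j\nu[p_j(1-p_j)]\le C$. For each admissible $\Xi$, the sequence $\nu[\Xi(p_j)]$ converges uniformly in $\beta$.*

*Proof.* Suppose that $p\notin I\cup(1-I)$ and $|p-\tilde p|<0.01$. Then $\Xi$ is affine between $p$ and $\tilde p$. Apply this to the two halves of a segment of length $2^{j+1}$, and use the symmetry $p\mapsto1-p$ of $\nu$. By Propositions 7 and 9,

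$$\big|\nu[\Xi(p_{j+1})]-\nu[\Xi(p_j)]\big|\le C_\Xi(w_j+q_j)\le C_\Xi\big(j^{-2}+j^{-\kappa/2}a_{\lfloor j/3\rfloor}\big). \tag{11}$$

Choose a concave admissible $\Xi$ with $\Xi(p)=p$ on $[0,0.4]$, so that $\Xi(p)\ge p(1-p)$. Lemma 6(c), (10) and (11) give

$$\sum_{j<N}a_j\le C+C\sum_{1\le j<N}j^{-\kappa/2}a_{\lfloor j/3\rfloor}.$$

The coefficient $j^{-\kappa/2}$ tends to zero and $a_j\le C$. The last sum can therefore be absorbed into the left side, and $\sum_ja_j\le C$.

The first claim now follows from (10). For any admissible $\Xi$, the sum of (11) over $j\ge N$ is at most $C_\Xi N^{-\kappa/2}$, which proves the second claim. ∎

### F. Proof of the Theorem

*Limiting frequencies.* We have $\nu[p_j(1-p_j)]=\frac12\operatorname{avg}_{y,y'}\|\chi_{(0,y)}-\chi_{(0,y')}\|^2$, with $y,y'$ ranging over the segment. By Lemma 5(a) and symmetry, $\|\chi_{(0,y)}-\chi_0\|$ is nondecreasing in $|y|$. Proposition 10 therefore shows that it is bounded.

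A stationary sequence in a Hilbert space with bounded partial sums is a coboundary. So $\chi_{(0,y)}-\chi_0=f_{(0,y)}-f$ for some $f\in L^2(\nu)$. By the mean ergodic theorem, there is a $p_\infty$, invariant under vertical shifts, such that $\|p_j(0)-p_\infty\|\to0$. The segments below the origin have the same limit. Since $w_j\to0$, almost everywhere $p_\infty$ avoids the interiors of $I$ and $1-I$.

Now work under $\mu$, with $\phi(0)$ fixed. Each side of each edge of $\mathbb T$ has a limiting frequency, which is the fraction of faces of the column $x_1=0$ with heights on that side. Convergence to these frequencies holds in mean square, summed over all edges.

Let $\mathcal K$ be the set of edges whose two sides both have frequency at least $0.43$. It is finite, because $p_\infty-\chi_0\in L^2(\nu)$. It is connected, and no three of its edges meet at a vertex. Hence $\mathcal K$ is a path, possibly empty.

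Choose an admissible $\Xi$ with values in $[0,1]$, equal to $0$ on $[0,0.40]$ and to $1$ on $[0.42,0.58]$. Since

$$|\Xi(p_j)-\Xi(p_\infty)|\le\mathbf 1[p_j\in I\cup(1-I)]+C(p_j-p_\infty)^2,$$

we obtain

$$\Phi(\beta):=\lim_j\nu[\Xi(p_j)]=\tfrac2n\,\mu\big[|\mathcal K|\big].$$

Each $\nu[\Xi(p_j)]$ is the $\mu$-mean of a local function. By Lemma 1(a) and the uniform convergence in Proposition 10, $\Phi$ is continuous at every regular $\beta$.

*If $M(\beta)=0$, then $\Phi(\beta)=0$.* Consider the set of axes that label the one or two middle edges of $\mathcal K$. This set is invariant under vertical shifts, so by Lemma 1(b) it is deterministic. Its law is invariant under permutations of the axes, and it has fewer than $n$ elements. It is therefore empty.

*If $\beta$ is regular and $M(\beta)>0$, then $\Phi(\beta)\ge2/n$.* By Lemma 1(a), the event $\mathcal K=\emptyset$ has probability $0$ or $1$. Suppose that it has probability $1$. We show that $M=0$, by an order–disorder exclusion argument of the kind used in Ref. [24].

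Orient every edge of $\mathbb T$ toward its more frequent side. At most one edge leaves each vertex, and all but finitely many edges point toward $\phi(0)$. So there is a unique sink, which we call the median.

Let $\mathcal G$ be the event that the heights on each of the segments $\{0\}\times[0,R)$ and $\{0\}\times[-R,0)$ have a unique median, and that these two medians are at even distance. For large $R=2^j$, both medians equal the limiting one with high probability. Hence, for any $\varepsilon>0$, we can choose $R$ such that $\mu(\mathcal G)>1-\varepsilon$.

Take a large free box symmetric about $x_1=0$. On each bond crossing this line, write

$$e^{\beta S\cdot S'}=\sum_\tau k_\tau(S)\,k_\tau(S').$$

The functions $k_\tau$ are $1$, $\sqrt{\cosh\beta-1}\,(S^i)^2$ and $\sqrt{\sinh\beta}\,S^i$, for $1\le i\le n$. An index of the last kind means that the bond is in $\eta$ and has axis $i$. By symmetry, the index sequence $\boldsymbol\tau$ has probability $\Psi(\boldsymbol\tau)^2$, where $\Psi$ is the normalized partition function of the left half with the factors $k_\tau$ inserted. The event $\mathcal G$ is determined by $\boldsymbol\tau$.

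Let $v$ be the left end of the bond between the two segments. Let $v'$ be the left end of any crossing bond above both segments. Multiplying $k_\tau$ by $S^1$ gives either $0$ or a constant multiple of a function $k_{\tau'}$ of the opposite parity. Hence

$$\langle S_v^1S_{v'}^1\rangle\le C_\beta\sum_{\boldsymbol\tau}|\Psi(\boldsymbol\tau)\Psi(\boldsymbol\tau')| ,$$

where the sum runs over the sequences with a nonzero contribution, and the map $\boldsymbol\tau\mapsto\boldsymbol\tau'$ is at most four-to-one.

This map changes the parity of the distance between the two medians. So $\boldsymbol\tau$ and $\boldsymbol\tau'$ cannot both lie in $\mathcal G$. The Cauchy–Schwarz inequality then gives $\langle S^1_vS^1_{v'}\rangle^{\rm f}\le C_\beta\sqrt\varepsilon$. By Lemma 1(a),

$$M^2=\lim_{v'\to\infty}\langle S_v\cdot S_{v'}\rangle^+=n\lim_{v'\to\infty}\langle S^1_vS^1_{v'}\rangle^{\rm f}=0 .$$

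This contradiction shows that $\mathcal K\ne\emptyset$ almost surely.

*Conclusion.* We have $\Phi=0$ below $\beta_n$, and $\Phi\ge2/n$ at all regular points above $\beta_n$. These points accumulate at $\beta_n$, so $\Phi$ is discontinuous there. Hence $\beta_n$ is not regular, which means that $L_n>0$. By Lemma 1(b), $M(\beta_n)>0$. ∎

## IV. Conclusions

We have proved that the square-lattice cross-polytope model has a first-order transition for every $n\ge3$, with jumps in both the energy and the magnetization at the ordering temperature. This establishes the discontinuities observed in Ref. [6] for $n=3,4,5,6,10$, and extends them to the whole family. Together with the known results for the simplex and hypercube families, it determines the order of the transition in all three infinite families of regular-polytope models.

The proof also explains the threshold. A white circuit limits the average frequency of a branch to $1/n$, whereas a black circuit forces it up to $1/2$. The gap between these values closes at $n=2$, where the tree becomes a line and the transition is continuous.

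Our argument gives no numerical value for $T_n$ or $L_n$. The conjecture of Ref. [6] that $L_n$ increases with $n$ remains open, as does the exponential decay of correlations in the disordered state at $T_n$. Sections III A–C use only lattice symmetry, reflection positivity and the boundedness of $\chi$. They may therefore be useful for other planar models with tree-valued heights, such as loop $O(n)$ models with integer $n\ge3$.
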